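\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\SH}{{\mathcal{H}}}
\newcommand{\SN}{{\mathcal{N}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\Op}{{\mathcal{O}p}}
\newcommand{\fe}{{\mathfrak{e}}}
\newcommand{\std}{{\mathrm{std}}}
\newcommand{\wG}{{\widetilde{G}}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title{Existence $h$--principle for transversely contact foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R30, 57R32, 53D35.}

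\begin{abstract}
We prove the analogue of Thurston's existence theorem for foliations with a transverse contact structure. On a closed manifold, in every codimension $2k+1\geq3$ and for leaves of every positive dimension, a contact Haefliger structure whose normal bundle is a quotient of the tangent bundle is homotopic to such a foliation. This yields an existence criterion, and a classification up to concordance, for hyperplane fields whose curvature has constant positive rank. In particular, every plane field with trivial normal bundle of odd rank at least $3$ is homotopic to a transversely contact foliation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this article is the existence problem for hyperplane fields without local invariants. We begin by placing it among the known $h$--principles for distributions, and then give the definitions needed to state the results.

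\subsection{Motivation}

A class of distributions has a purely global theory when its members are locally isomorphic. By a theorem of E.~Cartan, the classes that are in addition open are those of line fields, contact structures, even--contact structures and Engel structures. Their existence on closed manifolds is now understood. The even--contact case is due to D.~McDuff \cite{McD}, and the contact case in all dimensions to M.S.~Borman, Y.~Eliashberg and E.~Murphy \cite{BEM}. The list was completed by T.~Vogel \cite{Vo} and by R.~Casals, J.L.~P\'erez, \'A.~del Pino and F.~Presas \cite{CPPP}, who proved the existence $h$--principle for Engel structures. Later work has refined this result \cite{CPP,PV} and has treated other open conditions on distributions, see for instance \cite{Ma,JZ}.

Openness, however, is not necessary for the absence of local invariants. Let $\xi$ be a hyperplane field on an $n$--manifold whose local defining forms satisfy
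\begin{equation}\label{eq:rank}
\alpha\wedge(d\alpha)^k\neq0\ \text{ at every point},\qquad \alpha\wedge(d\alpha)^{k+1}\equiv0 .
\end{equation}
The theorem of Pfaff and Darboux states that $\xi$ is locally the pull--back of
$$\xi_\std=\ker\Big(dz-\sum_{i=1}^k y_i\,dx_i\Big)\subseteq T\R^{2k+1}$$
by a submersion. We call $\xi$ a \textbf{precontact structure} of rank $2k$. The fibres of these submersions form a foliation of codimension $2k+1$, so a precontact structure is the same as a \textbf{transversely contact foliation}. Every locally homogeneous hyperplane field satisfies \eqref{eq:rank} for some $k$. For example, the hyperplane field in the derived flag of an Engel structure, or of any Goursat distribution, satisfies it with $k=1$.

On open manifolds the existence of such structures is governed by the theory of M.~Gromov and A.~Haefliger \cite{Gr,Ha}; see also \cite{LM}. On closed manifolds there are three known cases. For $k=0$ it is W.~Thurston's theorem on codimension--one foliations \cite{Th2}, for $n=2k+1$ it is \cite{BEM}, and for $n=2k+2$ it is \cite{McD}.

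As soon as $n\geq 2k+3$, condition \eqref{eq:rank} contains a nonlinear differential equation, and convex integration does not apply. Thurston's theorem in higher codimension \cite{Th1} produces foliations, but it uses arbitrary isotopies of the transversals and Reeb components that are cut off in the transverse directions. Neither operation respects a contact structure. To our knowledge no general existence theorem was available in this range. This article treats all $k\geq1$ and $n>2k+1$.

\subsection{Statement of the results}

Fix $k\geq1$ and write $q=2k+1$. A \textbf{contact bundle} is a vector bundle $\nu$ of rank $q$, together with a hyperplane subbundle $\eta$ and a nondegenerate form $\Lambda^2\eta\longrightarrow\nu/\eta$. A \textbf{formal precontact structure} on $M$ is a subbundle $\tau\subseteq TM$ of corank $q$, together with the structure of a contact bundle on its normal bundle $TM/\tau$. Equivalently, it is a hyperplane field $\xi$ with a form $\Lambda^2\xi\longrightarrow TM/\xi$ of constant rank $2k$, whose kernel is $\tau$. It is \textbf{genuine} if this form is the curvature $(X,Y)\longmapsto[X,Y]$ mod $\xi$.

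As for ordinary foliations, bundle data alone are not sufficient in high dimensions (Example \ref{ex:bott}), and the formal object must include a Haefliger structure. Let $\Gamma$ be the groupoid of germs of contactomorphisms of $(\R^q,\xi_\std)$. A \textbf{$\Gamma$--structure} $\SH$ on $M$ is given by an open cover, smooth maps $f_a:U_a\longrightarrow\R^q$, and a cocycle $\gamma_{ab}$ with values in $\Gamma$ such that $f_a=\gamma_{ab}\circ f_b$. The bundles $f_a^*T\R^q$ glue to a contact bundle $\nu\SH$, and the differentials $df_a$ glue to a morphism $d\SH:TM\longrightarrow\nu\SH$. We say that $\SH$ is \textbf{regular} if $d\SH$ is onto. Regular $\Gamma$--structures are exactly the precontact structures of rank $2k$.

An \textbf{augmented $\Gamma$--structure} is a pair $(\SH,F)$, where $F:TM\longrightarrow\nu\SH$ is any fibrewise surjective morphism. It induces a formal precontact structure with $\tau=\ker F$. A homotopy of such pairs is a $\Gamma$--structure on $M\times[0,1]$ with an augmentation of each slice, depending continuously on the slice. Our main result is the following.

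\begin{theorem}\label{thm:main}
Let $M$ be a compact manifold of dimension $n>q$, and $A\subseteq M$ a closed set containing $\partial M$. Let $(\SH,F)$ be an augmented $\Gamma$--structure with $F=d\SH$ near $A$. Then $(\SH,F)$ is homotopic, relative to a neighbourhood of $A$, to a pair $(\SH',d\SH')$ in which $\SH'$ is a transversely contact foliation.
\end{theorem}

Two precontact structures on $M$ are \textbf{concordant} if they are induced on the two ends by a precontact structure on $M\times[0,1]$ whose leaves are transverse to the ends. Concordance of augmented $\Gamma$--structures is defined in the same way. The relative character of Theorem \ref{thm:main} gives a classification.

\begin{theorem}\label{thm:conc}
Let $M$ be closed of dimension $n>q$. The map $\SH\longmapsto(\SH,d\SH)$ induces a bijection from concordance classes of precontact structures of rank $2k$ to concordance classes of augmented $\Gamma$--structures.
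\end{theorem}

The existence problem is thereby reduced to a lifting problem in homotopy theory, which is often unobstructed.

\begin{corollary}\label{cor:exist}
A formal precontact structure on a closed manifold of dimension $n>q$ is homotopic to a genuine one if and only if its normal bundle is isomorphic, as a contact bundle, to that of a $\Gamma$--structure. In particular, every plane field with trivial normal bundle of rank $q$ is homotopic to a transversely contact foliation.
\end{corollary}

Hence a closed manifold with $2k+1$ pointwise independent vector fields carries a $1$--form satisfying \eqref{eq:rank}; here the case $n=q$ is \cite{BEM}. Every rank $2\leq 2k<n$ occurs on a closed parallelizable manifold, and every sphere $\NS^{4m+3}$ with $m\geq1$ has a transversely contact foliation of codimension $3$. For leaves of dimension two no hypothesis is needed.

\begin{corollary}\label{cor:two}
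On a closed manifold of dimension $2k+3$, every formal precontact structure of rank $2k$ is homotopic to a genuine one.
\end{corollary}

These results concern existence and concordance. We make no claim about homotopies through precontact structures.

\subsection{Structure of the paper}

As in \cite{BEM,CPPP}, the proof consists of a reduction to a local problem and a solution of that problem. Section \ref{sec:prelim} states the results that we quote.

Section \ref{sec:hole} solves the local problem, which is to fill a \textbf{hole} $\D^2\times U$ whose boundary is the suspension of a contact isotopy of a ball $U$. The notion of a hole, the use of turbulization, and the passage from one fillable isotopy to all of them by a perfectness theorem are Thurston's \cite{Th1}. His compactly supported model is replaced here by a half--turn of a \emph{closed} contact manifold, which we bring into the hole by means of a plug. Both pieces are built from even--contact structures by taking products with a circle.

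Section \ref{sec:red} reduces to holes. We follow Eliashberg and N.~Mishachev \cite{EM2} in confining the singularities of a Haefliger structure to wrinkles; for another approach to Thurston's theorem see \cite{Me}. The quotient of a wrinkle by its orthogonal symmetries is a manifold with corners, whose strata have dimensions $q$, $q+1$ and $q+2$. We treat these with \cite{BEM}, \cite{McD} and the filling of holes, respectively.

Section \ref{sec:proof} proves Theorem \ref{thm:main} and deduces the other statements.

\section{Preliminaries on Precontact Structures}\label{sec:prelim}

This section fixes conventions and states the $h$--principles and the perfectness theorem on which the argument rests.

\subsection{Conventions}

We abbreviate formal precontact structure to \textbf{formal structure}. Formal structures and their homotopies need only be continuous, since they can be smoothed afterwards. We write $\Op(A)$ for an unspecified neighbourhood of $A$, and a homotopy relative to $A$ is constant on $\Op(A)$. In Sections \ref{sec:hole} and \ref{sec:red} all hyperplane fields are cooriented.

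A smooth map transverse to $\tau$ pulls a formal structure back to a formal structure, and a genuine one to a genuine one. Suppose that a free circle action preserves a formal structure and has its orbits tangent to $\tau$. Then the structure is pulled back from the quotient, and it is genuine exactly where the structure on the quotient is.

\subsection{Contact and even--contact structures}

Genuine structures in dimension $q$ are contact structures, and in dimension $q+1$ they are even--contact structures. We use the following two results.

\begin{theorem}[{\cite[Theorem 1.1]{BEM}}]\label{thm:bem}
A cooriented formal structure on a $q$--manifold which is genuine near a closed set $A$ is homotopic, relative to $A$, to a contact structure.
\end{theorem}

\begin{theorem}[{\cite{McD}, \cite[Section 20.6]{EM3}}]\label{thm:mcduff}
A cooriented formal structure on a $(q+1)$--manifold which is genuine near a closed set $A$ is homotopic, relative to $A$, to an even--contact structure. The same holds for families parametrized by $[0,1]$, and an endpoint of the family which is already genuine can be kept fixed.
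\end{theorem}

\subsection{Contact isotopies}

For a contact manifold $Y$, let $\wG(Y)$ be the group of compactly supported contact isotopies starting at the identity, up to homotopy with fixed endpoints. It is the universal cover of the identity component of the group of compactly supported contactomorphisms. The first assertion below is the fragmentation lemma. The second is T.~Rybicki's theorem, in its version for the universal cover.

\begin{theorem}[\cite{Ba,Ry}]\label{thm:rybicki}
Let $Y$ be a closed, connected, cooriented contact manifold. For any open cover of $Y$, the group $\wG(Y)$ is generated by isotopies supported in members of the cover. Moreover, $\wG(Y)$ is equal to its commutator subgroup.
\end{theorem}

\subsection{Wrinkles}\label{ssec:wrinkles}

Let $n>q$ and $i+j=n-q$. Use coordinates $(y,z,x)\in\R^{q-1}\times\R\times\R^{n-q}$, with $x=(x_1,x_2)\in\R^i\times\R^j$, and coordinates $(y,t)$ on $\R^{q-1}\times\R$. The \textbf{standard wrinkle} is the restriction of
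$$w(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+|x_1|^2-|x_2|^2\big)$$
to an open neighbourhood $W$ of the disc $\{x=0,\ |y|^2+z^2\leq1\}$. A \textbf{regularized differential} of $w$ is a morphism
$$d_Rw=dw+b\,dz\otimes\partial_t,$$
where $b$ is a compactly supported function on $W$ with $3(|y|^2+z^2-1)+b>0$ along $\{x=0\}$. Such morphisms are surjective, and they form a convex set.

A map is \textbf{wrinkled} if it is a submersion outside finitely many disjoint open sets, on each of which it is a standard wrinkle up to diffeomorphisms of source and target. It then has a regularized differential, well defined up to homotopy.

\begin{theorem}[\cite{EM1}]\label{thm:wrinkle}
Let $f:\D^n\longrightarrow\R^q$ be smooth, and let $F:T\D^n\longrightarrow f^*T\R^q$ be a fibrewise surjection equal to $df$ near $\partial\D^n$. Then $(f,F)$ is homotopic relative to $\partial\D^n$, through maps covered by fibrewise surjections, to $(g,d_Rg)$ for a wrinkled map $g$.
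\end{theorem}

\section{Holes and Their Fillings}\label{sec:hole}

Here we solve the basic extension problem for leaves of dimension two. Subsection \ref{ssec:holes} sets it up. Subsection \ref{ssec:half} solves it when the transversal is a particular closed contact manifold, and Subsections \ref{ssec:plug} and \ref{ssec:fill} transfer the solution to a ball.

\subsection{Holes}\label{ssec:holes}

Let $(Y,\zeta)$ be a contact manifold and $\Sigma$ a compact surface. A \textbf{connection} on $\Sigma\times Y$ is a $2$--plane field $\tau$ which is transverse to the fibres $\{p\}\times Y$ and equals $T\Sigma$ outside a compact subset of $Y$. Connections form an affine space. Since $T(\Sigma\times Y)/\tau$ is identified with $TY$, a connection and $\zeta$ determine a formal structure, which we call \textbf{horizontal}. It is genuine exactly where the connection is flat and its parallel transport preserves $\zeta$.

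\begin{definition}
A \textbf{hole} is a horizontal structure on $\D^2\times Y$ which is genuine near $\partial\D^2\times Y$. Its \textbf{holonomy} is the element of $\wG(Y)$ given by parallel transport around $\partial\D^2$. The hole is \textbf{fillable} if it is homotopic to a genuine structure by a homotopy of formal structures with compact support in $\operatorname{int}\D^2\times Y$.
\end{definition}

The filling is not required to be horizontal. Every element of $\wG(Y)$ is the holonomy of some hole.

\begin{lemma}\label{lem:normal}
Whether a hole is fillable depends only on its holonomy. The holonomies of fillable holes form a normal subgroup $\SN(Y)\subseteq\wG(Y)$.
\end{lemma}

\begin{proof}
Let two holes have the same holonomy, with parallel transports $f_t$ and $f'_t$ along the boundary. Then $f'_tf_t^{-1}$ is a contractible loop of contactomorphisms. It extends to a fibrewise contactomorphism of $\D^2\times Y$ identifying the two connections over $\partial\D^2$. Using parallel transport along radial segments, we can arrange that it identifies them over a collar. Linear interpolation of the connections is then a homotopy relative to the boundary. This proves the first claim.

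The trivial hole is genuine. Reflecting the disc inverts the holonomy, and applying a fixed contactomorphism to all fibres conjugates it. Finally, given $u,v\in\wG(Y)$, there is a hole with holonomy $uv$ which is genuine outside two disjoint subdiscs, over which it restricts to holes with holonomies $u$ and $v$. Thus $\SN(Y)$ is closed under products.
\end{proof}

The goal of this section is the following result.

\begin{theorem}\label{thm:fill}
Let $U$ be an open $q$--ball with a contact structure that embeds in $(\R^q,\xi_\std)$. Then every hole on $\D^2\times U$ is fillable.
\end{theorem}

\subsection{The half--turn}\label{ssec:half}

The dilations $\delta_\theta(x,y,z)=(e^\theta x,e^\theta y,e^{2\theta}z)$ preserve $\xi_\std$. Let $S\subseteq\R^q$ be the unit sphere. The map $(\theta,v)\longmapsto\delta_\theta(v)$ identifies $\R\times S$ with $\R^q\setminus\{0\}$, and so gives $\R\times S$ a contact structure invariant under translations. For the rest of this section
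$$Y=(\R/\Z)\times S$$
carries the quotient contact structure $\zeta$. The \textbf{half--turn} $g\in\wG(Y)$ is the isotopy $(\theta,v)\longmapsto(\theta+t/2,v)$, $t\in[0,1]$.

\begin{lemma}\label{lem:half}
The half--turn belongs to $\SN(Y)$.
\end{lemma}

\begin{proof}
Let $(r,\varphi)$, with $\varphi\in\R/\Z$, be polar coordinates on $\D^2$. A nowhere vanishing $1$--form $\beta$ on $\D^2\times\R/\Z$ defines a surjection
$$T(\D^2\times Y)\longrightarrow TY,\qquad X\longmapsto\beta(X)\,\partial_\theta+d\mathrm{pr}_S(X),$$
and hence a formal structure $\fe(\beta)$. This structure is genuine wherever $\beta$ is closed. Indeed, if $\beta=du$ locally, then $\fe(\beta)$ is the pull--back of the translation invariant contact structure by the submersion $(u,\mathrm{pr}_S)$ to $\R\times S$.

Let $c(r)$ equal $0$ near $r=0$ and $1/2$ near $r=1$, and put $\beta_0=d\theta-c(r)\,d\varphi$. Then $\fe(\beta_0)$ is a hole with holonomy $g$. Choose a function $0\leq a(r)\leq1$ which equals $1$ near $r=0$ and $r=1$ and vanishes near $r=1/2$. Define
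$$\beta_1=\begin{cases}a\,d\theta+(1-a)\,dr,& r\leq1/2,\\[2pt] a\,(d\theta-\tfrac12d\varphi)+(1-a)\,dr,& r\geq1/2.\end{cases}$$
For $0\leq t<1$ the form $(1-t)\beta_0+t\beta_1$ is positive on $\partial_\theta$, and $\beta_1$ is nowhere zero. Thus $\fe(\beta_0)$ is homotopic to $\fe(\beta_1)$ relative to the boundary. The latter is genuine near $r=0$, $r=1/2$ and $r=1$.

On the region $\{0<r<1/2\}$ consider the free circle action generated by $\partial_\varphi$. On the region $\{1/2<r<1\}$ consider the one generated by $2\partial_\varphi+\partial_\theta$. In both cases the action preserves $\fe(\beta_1)$ and its orbits are tangent to $\tau$. So on each region $\fe(\beta_1)$ descends to a quotient of dimension $q+1$, where it is genuine outside a compact set. Apply Theorem \ref{thm:mcduff} on the two quotients and pull the resulting compactly supported homotopies back.
\end{proof}

The next step is the usual displacement argument for simplicity of transformation groups \cite{Ba}.

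\begin{proposition}\label{prop:closed}
Every hole on $\D^2\times Y$ is fillable.
\end{proposition}

\begin{proof}
The endpoint $g_1$ of the half--turn has no fixed points. Choose an open cover of $Y$ so fine that the union $O$ of any two intersecting members satisfies $g_1(O)\cap O=\emptyset$. Let $u,v\in\wG(Y)$ be supported in members of this cover. If these members are disjoint, then $u$ and $v$ commute.

Otherwise both are supported in a set $O$ as above. The element $u'=gu^{-1}g^{-1}$ is represented by the isotopy $g_1u_t^{-1}g_1^{-1}$, which is supported in $g_1(O)$. Hence $u'$ commutes with $v$, and $[u,v]=[uu',v]$. Now $uu'=(ugu^{-1})g^{-1}$ lies in $\SN(Y)$ by Lemmas \ref{lem:normal} and \ref{lem:half}, and therefore so does $[u,v]$.

By Theorem \ref{thm:rybicki}, the quotient $\wG(Y)/\SN(Y)$ is thus both abelian and perfect. It is therefore trivial.
\end{proof}

\subsection{A plug with a closed transversal}\label{ssec:plug}

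Let $U$ be as in Theorem \ref{thm:fill} and let $B\subseteq U$ be a closed ball. Dilating $B$ into a Darboux chart of $Y$, we obtain a contact embedding $\Op(B)\longrightarrow Y$, which we treat as an inclusion. Set
$$P=([0,1]\times B)\cup([1,2]\times Y)\subseteq[0,2]\times Y,$$
with the even--contact structure pulled back from $Y$. The \textbf{product structure} on $[0,1]\times U$ is the one pulled back from $U$.

\begin{lemma}\label{lem:plug}
There are an even--contact structure $\SE$ on $[0,1]\times U$ and a number $\varepsilon>0$ such that:
\begin{itemize}
\item[a.] $\SE$ is homotopic to the product structure through formal structures, by a homotopy with compact support in $(\varepsilon,1-\varepsilon)\times U$;
\item[b.] there is an embedding $P\longrightarrow[0,1)\times U$, equal to the inclusion on $[0,\varepsilon]\times B$, which pulls $\SE$ back to the structure of $P$.
\end{itemize}
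\end{lemma}

\begin{proof}
The pull--back of $\xi_\std$ by the submersion
$$\R\times\R^q\longrightarrow\R^q,\qquad(\theta,v)\longmapsto\delta_\theta(v),$$
is invariant under translations in $\theta$. It therefore defines an even--contact structure on the solid torus $T=(\R/\Z)\times\D^q$. Its kernel is transverse to $\partial T$, and the contact structure induced on $\partial T$ is $(Y,\zeta)$. Flowing inwards along the kernel identifies a collar of $\partial T$ with $[1,2]\times Y$. Thus $P$ is contained in the even--contact manifold $\widehat P=([0,1]\times B)\cup T$.

Up to rounding corners, $\widehat P$ is a ball with one orientable $1$--handle attached. So it embeds in $[0,1)\times U$, by an embedding which is the inclusion near $\{0\}\times B$ and sends the rest of $\widehat P$ to the interior. We extend its even--contact structure to a neighbourhood, keeping the product structure near $\{0\}\times B$.

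On $\Op(\widehat P)$ we now have two formal structures, this one and the product structure. Both have oriented kernels and cooriented hyperplanes, and they agree near $\{0\}\times B$. As $\widehat P$ is connected, they induce the same orientation. They are thus sections of a bundle whose fibre is homotopy equivalent to $SO(2k+2)/U(k)$. This space is simply connected, because $\pi_1U(k)\longrightarrow\pi_1SO(2k+2)$ is onto for $k\geq1$.

Relative to $\{0\}\times B$, the space $\widehat P$ has the homotopy type of a $1$--complex. Hence the two sections are homotopic relative to $\{0\}\times B$. Cutting this homotopy off outside a neighbourhood of $\widehat P$, we deform the product structure, with compact support in $(0,1)\times U$, to a formal structure which is the given even--contact structure near $\widehat P$. Theorem \ref{thm:mcduff}, relative to $\widehat P$ and to the complement of a larger compact set, produces $\SE$. Finally, take $\varepsilon$ small.
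\end{proof}

\subsection{The proof of Theorem \ref{thm:fill}}\label{ssec:fill}

Let $f\in\wG(U)$. By Lemma \ref{lem:normal} it suffices to fill one hole with holonomy $f$. Choose a closed ball $B\subseteq U$ whose interior contains the support of an isotopy representing $f$, and let $\SE$ be given by Lemma \ref{lem:plug}.

Identify a collar of $\partial\D^2$ with $\NS^1\times[0,1]$, the boundary being $\NS^1\times\{0\}$. Define a genuine structure $\fe_1$ on $\D^2\times U$ as the pull--back of $\SE$ on $\NS^1\times[0,1]\times U$, and as the pull--back of the contact structure of $U$ elsewhere. By Property (b), it contains the region $\NS^1\times P$. We regard this region as a subset of $\Sigma\times Y$, where $\Sigma=\NS^1\times[0,2]$. On it, $\fe_1$ is the horizontal structure of the trivial connection.

Choose a small disc $\Delta\subseteq\NS^1\times(1,2)$ and a thin strip in $\Sigma$ joining $\NS^1\times\{0\}$ to $\Delta$. Suspend the isotopy $f$ across this strip, and cut the resulting connection off over $\Delta$. We obtain a connection $\nabla$ on $\Sigma\times Y$ which
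\begin{itemize}
\item[-] is trivial outside a compact subset of $\operatorname{int}B$, and near $\NS^1\times\{2\}$,
\item[-] has holonomy $f$ along $\NS^1\times\{0\}$,
\item[-] is flat and preserves $\zeta$ over a neighbourhood of $\Sigma\setminus\operatorname{int}\Delta$.
\end{itemize}
By the first property we may replace $\fe_1$ on $\NS^1\times P$ by the horizontal structure of $\nabla$. This gives a formal structure $\fe_2$ on $\D^2\times U$. It is genuine except on $\Delta\times Y$, where it is a hole. By Proposition \ref{prop:closed}, $\fe_2$ is homotopic to a genuine structure, with compact support in the interior.

It remains to see that $\fe_2$ is homotopic, in the same sense, to a hole on $\D^2\times U$. Multiply $\nabla$, viewed as its difference with the trivial connection, by a cut--off function which equals $1$ near $\NS^1\times\{0\}$ and is supported in $\NS^1\times[0,\varepsilon)$. The linear homotopy to this new connection takes place in $\NS^1\times P$ and is relative to the boundary. Its endpoint agrees with $\fe_1$ outside $\NS^1\times[0,\varepsilon)\times B$. We can then undo the plug by Property (a). The result is a horizontal structure on $\D^2\times U$ with holonomy $f$, as required.\hfill$\Box$

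\section{Reducing to Holes}\label{sec:red}

In this section we remove the singularities of a wrinkle. The statement is the following.

\begin{theorem}\label{thm:red}
Let $w:W\longrightarrow\R^q$ be a standard wrinkle, and $\zeta$ any contact structure on a neighbourhood of its image. Then the augmented $\Gamma$--structure $(w^*\zeta,d_Rw)$ is homotopic, with compact support in $W$, to a pair $(\SH',d\SH')$ with $\SH'$ regular.
\end{theorem}

Subsection \ref{ssec:families} uses Theorem \ref{thm:fill} to turn families of even--contact structures into foliations with leaves of dimension two. Subsections \ref{ssec:quotient} and \ref{ssec:proofred} apply this to a quotient of the wrinkle.

\subsection{Families of even--contact structures}\label{ssec:families}

\begin{proposition}\label{prop:family}
Let $C$ be a $(q+1)$--manifold. Let $\fe$ be a formal structure on $C\times[0,1]$ which is genuine outside a compact set, and whose kernel is transverse to every slice $C\times\{\sigma\}$. Then $\fe$ is homotopic, with compact support, to a genuine structure, through formal structures transverse to the two end slices. If the structure induced on an end slice is genuine from the start, the homotopy does not change it.
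\end{proposition}

\begin{proof}
Choose a vector field $V$ tangent to the kernel of $\fe$ with $d\sigma(V)=1$, and keep it fixed. Any family of formal structures on the slices determines a formal structure on $C\times[0,1]$, by adding $V$ to the kernel. If the family consists of even--contact structures, this formal structure is genuine exactly where the flow of $V$ preserves the family.

By Theorem \ref{thm:mcduff} we may assume that the slices carry even--contact structures $\SE_\sigma$. There is a compact set $K\subseteq C$ such that $V$ preserves the family outside $K\times[0,1]$. We will show that each $\sigma_0\in[0,1]$ has a neighbourhood with the following property.
\begin{itemize}
\item[$(*)$] For every closed interval $J$ in this neighbourhood, the structure on $C\times J$ is homotopic, with compact support and without changing the structures on the two end slices, to a genuine structure which is $V$--invariant near these slices.
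\end{itemize}
This suffices: we subdivide $[0,1]$ into such intervals, and $V$--invariance ensures that the resulting genuine structures glue smoothly. The homotopies below keep $V$ in the kernel near the end slices.

\underline{Trivializing near $\sigma_0$.} Choose compact domains $K_1,K_2\subseteq C$ with $K\subseteq\operatorname{int}K_1$ and $K_1\subseteq\operatorname{int}K_2$. For $\sigma$ close to $\sigma_0$, the flow of $V$ embeds $K_2\times\{\sigma_0\}$ in the slice $C\times\{\sigma\}$, and the image of $\operatorname{int}K_1$ contains $K$. In this trivialization $V=\partial_\sigma$. The family becomes a path of even--contact forms $\alpha_\sigma$ on $K_2$, which we may take to be independent of $\sigma$ outside $K_1$.

Choose functions $\chi_1,\ldots,\chi_m\geq0$ whose sum is $1$ on $K_1$, such that each $\chi_l$ is supported in the interior of a flowbox for the kernel of $\alpha_{\sigma_0}$. We take these flowboxes inside $\operatorname{int}K_2$, with closed Darboux balls as transversals.

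There is a convex $C^\infty$--neighbourhood $\SO$ of $\alpha_{\sigma_0}$, consisting of even--contact forms, with the following property. For every $\alpha\in\SO$ and every $l$, the support of $\chi_l$ lies in the interior of a flowbox $[0,1]\times U$ for the kernel of $\alpha$, where $U$ is a ball as in Theorem \ref{thm:fill} and the levels $\{u\}\times U$ are transverse to the kernels of all forms in $\SO$. Indeed, flow along the kernel of $\alpha$ from a slightly smaller ball in the original transversal. By Gray's stability theorem, the contact structure induced by $\alpha$ on this ball still embeds in $(\R^q,\xi_\std)$.

\underline{Fragmenting the path.} For $J=[\sigma_1,\sigma_2]$ put
$$\alpha^l=\alpha_{\sigma_1}+(\chi_1+\cdots+\chi_l)(\alpha_{\sigma_2}-\alpha_{\sigma_1}),\qquad l=0,\ldots,m.$$
Then $\alpha^0=\alpha_{\sigma_1}$ and $\alpha^m=\alpha_{\sigma_2}$. If $J$ is close enough to $\sigma_0$, all the forms $\alpha^l$ and all the $\alpha_\sigma$ with $\sigma\in J$ lie in $\SO$. By convexity we may deform the path $\alpha_\sigma$, with fixed endpoints, to the polygonal path with vertices $\alpha^0,\ldots,\alpha^m$, parametrized so as to be constant near each vertex. This deformation is supported in $K_1$.

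Consider the $l$th edge, parametrized by an interval $J_l$. Along it the form changes only on the support of $\chi_l$, which lies in a flowbox $[0,1]\times U$ for $\alpha^{l-1}$. So over $J_l$ the formal structure is genuine outside a compact subset of the interior of $R\times U$, where $R$ is the rectangle $[0,1]\times J_l$. On $R\times U$ its kernel is a connection. It induces on each fibre a genuine contact structure, which outside a compact subset of $U$ does not depend on the fibre.

Gray's theorem with parameters in $R$ gives a fibre--preserving diffeomorphism of $R\times U$, equal to the identity outside a compact subset of $U$, after which all these contact structures are equal. After rounding the corners of $R$ we have a hole, and Theorem \ref{thm:fill} fills it. Doing this for every $l$ proves $(*)$.
\end{proof}

\subsection{The quotient of a wrinkle}\label{ssec:quotient}

We use the notation of Subsection \ref{ssec:wrinkles}. For $\lambda>0$ define
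$$h=3(|y|^2+z^2-1)+2\lambda|x|^2 .$$
If $\lambda$ is large and $\delta>0$ is small, the ellipsoid $\{h\leq\delta\}$ is contained in $W$. Since regularized differentials form a convex set, we may replace $W$ by $\{h<\delta\}$. This set is contractible, so the pull--back of $\zeta$ to it can be cooriented.

Introduce the functions
$$s_1=e^{-2\lambda z}|x_1|^2,\qquad s_2=e^{2\lambda z}|x_2|^2,$$
and write $s=(s_1,s_2)$. If $i=0$ or $j=0$, the corresponding variable is omitted from all formulas. In these variables
$$h=3(|y|^2+z^2-1)+2\lambda\rho,\qquad \rho=e^{2\lambda z}s_1+e^{-2\lambda z}s_2 .$$
The map $\Pi(y,z,x)=(y,z,s)$ is a smooth proper map from $W$ onto the manifold with corners
$$Q=\{(y,z,s):\ s_1,s_2\geq0,\ h<\delta\}.$$
The sets $\{h\leq\delta'\}$ with $\delta'<\delta$ are compact and exhaust $Q$. Let $Z=\{s=0\}\subseteq Q$, an open $q$--ball.

At each point, the image of $d\Pi$ is the tangent space to the stratum of $Q$ containing the image point. We therefore call a formal structure on $Q$ \textbf{admissible} if its kernel is transverse to $Z$ and to the faces $\{s_1=0\}$ and $\{s_2=0\}$. Admissible structures pull back under $\Pi$ to formal structures on $W$, and genuine ones pull back to genuine ones. We call a formal structure \textbf{graphical} if its kernel is transverse to all the $q$--dimensional fibres $\{s=\text{constant}\}$. Graphical structures are admissible.

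The wrinkle factors as $w=\bar w\circ\Pi$, where
$$\bar w(y,z,s)=\big(y,\ z^3+3(|y|^2-1)z+e^{2\lambda z}s_1-e^{-2\lambda z}s_2\big).$$
The exponential weights have been chosen so that the $z$--derivative of the last component of $\bar w$ is precisely $h$. Choose a compactly supported function $b$ on $Q$ with $h+b>0$ everywhere, and put
$$\bar F=d\bar w+b\,dz\otimes\partial_t .$$
On each fibre $\{s=\text{constant}\}$, the matrix of $\bar F$ is triangular with diagonal $(1,\ldots,1,h+b)$. Hence $\bar F$ and $\zeta$ define a graphical formal structure $\fe_0$ on $Q$, which is genuine outside the support of $b$. Moreover, $\bar F\circ d\Pi$ is a regularized differential of $w$.

\subsection{Proof of Theorem \ref{thm:red}}\label{ssec:proofred}

We first deform $\fe_0$ to a genuine structure, in two steps, and then lift the deformation to $\Gamma$--structures.

\underline{The corner.} The restriction $\fe_0|_Z$ is a formal structure on a $q$--ball, genuine outside a compact set. By Theorem \ref{thm:bem} it is homotopic, with compact support, to a contact structure $\zeta'$.

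Outside a compact set, projection along the leaves of $\fe_0$ defines a retraction of a neighbourhood of $Z$ onto $Z$. Interpolating it with $(y,z,s)\longmapsto(y,z)$, we obtain a retraction $\pi:\Op(Z)\longrightarrow Z$ which agrees with this projection outside a larger compact set. As $\pi$ is the identity on $Z$, it restricts to a local diffeomorphism on each nearby fibre.

The graphical structures $\fe_0$ and $\pi^*(\fe_0|_Z)$ agree outside a compact set and induce the same structure on $Z$. A graphical structure consists of a formal structure on each fibre and a complement to the fibres, and such complements form an affine space. Hence these two structures are homotopic near $Z$ through graphical structures, with compact support. Follow this homotopy by the pull--back under $\pi$ of the homotopy from $\fe_0|_Z$ to $\zeta'$, and cut the result off away from $Z$. We have deformed $\fe_0$, with compact support and through graphical structures, to a structure $\fe'$ which equals $\pi^*\zeta'$ near $Z$.

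\underline{The complement of the corner.} The structure $\fe'$ is genuine outside a compact subset of $Q\setminus Z$. If $i=0$ or $j=0$, then $Q\setminus Z$ is a manifold of dimension $q+1$, and we apply Theorem \ref{thm:mcduff}.

Otherwise, let $\sigma=s_2/(s_1+s_2)$. The functions $(y,z,\rho,\sigma)$ identify $Q\setminus Z$ with $C\times[0,1]$, where
$$C=\{(y,z,\rho):\ \rho>0,\ 3(|y|^2+z^2-1)+2\lambda\rho<\delta\}.$$
The two end slices are the faces of $Q$. Every slice is a union of fibres $\{s=\text{constant}\}$, so the kernel of $\fe'$ is transverse to it. Thus Proposition \ref{prop:family} applies.

In both cases we obtain a compactly supported homotopy $\fe_u$, $u\in[0,1]$, of admissible structures on $Q$, from $\fe_0$ to a genuine structure $\fe_1$. Let $\tau_u$ be the kernel of $\fe_u$.

\underline{The Haefliger structure.} Let $\SH_0=\bar w^*\zeta$, and let $\SH_1$ be the regular $\Gamma$--structure defined by $\fe_1$. Choose $\delta_1<\delta_2<\delta$ such that both $b$ and the homotopy $\fe_u$ are supported in $\{h<\delta_1\}$. Then $\SH_0=\SH_1$ on $\{h>\delta_1\}$. Put $Q_\infty=\{h\geq\delta_2\}$.

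The vector field $\partial_{s_1}+\partial_{s_2}$ points into $Q$ along the faces, and $h$ increases strictly along it. Multiply it by a nonnegative function which equals $1$ near $\{h\leq\delta_1\}$ and vanishes near $Q_\infty$. The forward flow gives a homotopy, relative to $Q_\infty$, from the identity to a smooth map $\psi:Q\longrightarrow\{h>\delta_1\}$. Consequently
$$\SH_0\simeq\psi^*\SH_0=\psi^*\SH_1\simeq\SH_1$$
by a homotopy $\SH_u$ which is constant near $Q_\infty$.

We now have two contact bundles over $Q\times[0,1]$, namely $TQ/\tau_u$ and $\nu\SH_u$. They are identified over
$$(Q\times\{0,1\})\cup(Q_\infty\times[0,1]),$$
by $\bar F$ at $u=0$, by $d\SH_1$ at $u=1$, and by the common value of these over $Q_\infty$. Flowing along $\partial_{s_1}+\partial_{s_2}$ shows that $Q_\infty$ is a deformation retract of $Q$. Hence the displayed set is a deformation retract of $Q\times[0,1]$, and the identification extends to all of $Q\times[0,1]$.

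This yields surjections $\bar F_u:TQ\longrightarrow\nu\SH_u$ with kernel $\tau_u$, joining $\bar F$ to $d\SH_1$. Since each $\fe_u$ is admissible, $\bar F_u\circ d\Pi$ is surjective. The family $(\Pi^*\SH_u,\bar F_u\circ d\Pi)$ is the required homotopy. Its support is compact because $\Pi$ is proper.\hfill$\Box$

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}

We now pass from wrinkles to arbitrary $\Gamma$--structures, and then derive the remaining statements of the introduction.

\subsection{Proof of Theorem \ref{thm:main}}

By Haefliger's graph construction \cite{Ha}, there are a manifold $N$ with a transversely contact foliation $\SF$ and a smooth map $f:M\longrightarrow N$ such that $\SH=f^*\SF$. The augmentation is then a surjection $F:TM\longrightarrow f^*(TN/T\SF)$, which near $A$ is induced by $df$.

Triangulate $M$ so finely that $f$ sends each simplex into a chart of $\SF$, and that $F=d\SH$ near the union $A'$ of the closed simplices meeting $A$. Transversality to $\SF$ is an open differential relation, invariant under diffeomorphisms of $M$. Such relations satisfy Gromov's local $h$--principle near polyhedra of positive codimension, in its relative and $C^0$--dense form \cite[Section 7.2]{EM3}. We may therefore deform $(f,F)$, relative to $A'$, so that $F$ is induced by $df$ near the union of $A'$ and the $(n-1)$--skeleton. The change in $f$ is $C^0$--small, so each simplex is still sent into its chart.

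On each remaining $n$--simplex, compose $f$ with the submersion from the chart to $(\R^q,\xi_\std)$. Theorem \ref{thm:wrinkle}, applied to a large ball in the interior of the simplex, deforms this map and its augmentation to a wrinkled map with its regularized differential. The deformation is constant near the boundary of the simplex, so it defines a homotopy of augmented $\Gamma$--structures on $M$.

The resulting pair is regular, and augmented by its differential, outside finitely many disjoint open sets. On each of these it has the form $(w^*\zeta,d_Rw)$, where $\zeta$ is the expression of $\xi_\std$ in the target coordinates of the wrinkle. Theorem \ref{thm:red} concludes the proof.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:conc} and Corollary \ref{cor:exist}}

A homotopy of augmented $\Gamma$--structures defines a concordance, so the map in Theorem \ref{thm:conc} is onto by Theorem \ref{thm:main}. For injectivity, let $(\SH,F)$ be an augmented $\Gamma$--structure on $M\times[0,1]$ inducing two given precontact structures on the ends. Attach collars on which $\SH$ is a product. On these collars, keep $F$ equal to $d\SH$ on $TM$, and deform its value on the interval direction linearly to zero. Then $F=d\SH$ near the boundary, and Theorem \ref{thm:main} gives a concordance. This proves Theorem \ref{thm:conc}.

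For Corollary \ref{cor:exist}, homotopic formal structures have isomorphic normal bundles, so the condition is necessary. Conversely, an isomorphism $TM/\tau\cong\nu\SH$ of contact bundles is an augmentation of $\SH$ inducing the given formal structure, and Theorem \ref{thm:main} applies. If $TM/\tau$ is trivial, give it the constant contact bundle structure and let $\SH$ be defined by a constant map $M\longrightarrow\R^q$.\hfill$\Box$

\subsection{Proof of Corollary \ref{cor:two}}

Let $G$ be the structure group of contact bundles. The normal bundle defines a map $B\Gamma\longrightarrow BG$. Its homotopy fibre $\overline{B\Gamma}$ classifies $\Gamma$--structures with a trivialization of the normal contact bundle \cite{Ha}. We need the following connectivity statement. We do not claim it as new, compare \cite{McD,Na}, but it follows quickly from the results above.

\begin{lemma}\label{lem:conn}
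The space $\overline{B\Gamma}$ is $(q+1)$--connected.
\end{lemma}

\begin{proof}
We show that any two maps from the torus $T^{q+1}$ to $\overline{B\Gamma}$ are homotopic. Augment the two corresponding $\Gamma$--structures by the same constant surjection $TT^{q+1}\longrightarrow\R^q$. Theorem \ref{thm:main} deforms them to even--contact structures $\SE_0$ and $\SE_1$, and we carry the trivializations along. By construction, $\SE_0$ and $\SE_1$ are joined by a path of formal structures with trivialized normal bundles.

Regard this path as a formal structure on $T^{q+1}\times[0,1]$, by adding the interval direction to the kernel. Proposition \ref{prop:family} deforms it to a genuine structure without changing $\SE_0$ and $\SE_1$. The trivializations at the ends thus extend over this concordance, which gives the required homotopy.

In particular, $\overline{B\Gamma}$ is connected and every map $T^j\longrightarrow\overline{B\Gamma}$ with $j\leq q+1$ is null--homotopic. The case $j=1$ gives simple connectivity. For $2\leq j\leq q+1$, compose a map from $\NS^j$ with a degree one map $T^j\longrightarrow\NS^j$. This shows that the Hurewicz homomorphism vanishes in degree $j$, and the Hurewicz theorem gives $\pi_j=0$ by induction.
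\end{proof}

If $\dim M=q+2$, the obstructions to lifting a map $M\longrightarrow BG$ to $B\Gamma$ have coefficients in the groups $\pi_j\overline{B\Gamma}$ with $j\leq q+1$, and so they vanish. Every contact bundle on $M$ is thus the normal bundle of a $\Gamma$--structure, and Corollary \ref{cor:exist} applies.\hfill$\Box$

\medskip

Finally, the Haefliger structure cannot be omitted from Theorem \ref{thm:main} in general.

\begin{example}\label{ex:bott}
Let $M=\mathbb{CP}^{2k+2}\times T^{2k+1}$, and let $L$ be the pull--back of the hyperplane line bundle. The Euler sequence gives $TM\cong L^{\oplus(2k+3)}\oplus\R^{2k-1}$. So the contact bundle $\nu=L\oplus\mathbb{C}^{k-1}\oplus\R$ is the normal bundle of a formal precontact structure on $M$. The real class $p_1(\nu)^{k+1}=c_1(L)^{2k+2}$ is nonzero and has degree $4k+4>2q$. By Bott's vanishing theorem \cite{Bo}, $\nu$ is not the normal bundle of any foliation.
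\end{example}

\end{document}
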